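\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\be}{\mathbf e}
\newcommand{\pc}{p_{\mathrm c}}
\newcommand{\pco}{p_{\mathrm c}^{\mathrm o}}
\newcommand{\tF}{\widetilde F}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Time constants beyond the percolation cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In first-passage percolation, the edges of $\bbZ^d$ carry independent weights, and the time constant is the asymptotic cost of travel per unit distance. Van den Berg and Kesten showed in 1993 that making the weights more variable strictly lowers the time constant, provided that the edges of minimal weight are subcritical for oriented percolation. Marchand removed this hypothesis in the plane in 2002. Auffinger, Damron and Hanson list its removal for $d\ge3$ as an open problem.

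We remove it in every dimension, and characterise the directions in which the inequality is strict. The main step shows that the limit shape is tangent to the $\ell^1$ ball wherever the two touch, which extends a planar theorem of Auffinger and Damron. The proof adapts an idea from the work of Archer, Hartarsky, Kolesnik, Olesker-Taylor, Schapira and Valesin on Catalan percolation: enhance entire rows at once, and read off a strict gain in edge speed from translation invariance.
\end{abstract}

\section{Introduction}

\subsection{Comparing time constants}

First-passage percolation is a basic model of random growth and of random metrics (see Kesten \cite{Kesten} and Auffinger, Damron and Hanson \cite{ADH} for background). Its time constant can almost never be computed, so much of what is known about it comes from comparing one weight distribution with another.

Fix $d\ge2$ and a law $F$ on $[0,\infty)$. All laws in this paper have finite mean. Give the nearest-neighbour edges $e$ of $\bbZ^d$ independent weights $t_e$ with law $F$. The \emph{cost} $T(\pi)$ of a path $\pi$ is the sum of its weights, and $T(u,v)$ is the infimum of the costs of paths from $u$ to $v$. A path attaining the infimum is a \emph{geodesic}. For $x\in\bbR^d$, the \emph{time constant}
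\[
\mu_F(x)=\lim_{n\to\infty}\frac{T(0,\lfloor nx\rfloor)}n
\]
exists almost surely and in $L^1$. It is a seminorm with the symmetries of the lattice. It is a norm if $F(\{0\})<\pc$, the bond percolation threshold of $\bbZ^d$, and it vanishes identically otherwise \cite{Kesten}. Its unit ball is the \emph{limit shape}.

We write $|\cdot|$ for the $\ell^1$ norm, $\be_1,\dots,\be_d$ for the standard basis, and $r=r(F)$ for the minimum of the support of $F$. Thus $\mu_F(x)\ge r|x|$.

A law $\tF$ is \emph{more variable} than $F$, written $\tF\prec F$, if
\[
\int\phi\,d\tF\le\int\phi\,dF
\]
for every concave non-decreasing $\phi:[0,\infty)\to\bbR$. This covers both lowering the weights and spreading them out around their mean. Passage times are concave and non-decreasing in the weights, so $\tF\prec F$ implies $\mu_{\tF}\le\mu_F$.

Van den Berg and Kesten \cite{BK} proved that $\mu_{\tF}(\be_1)<\mu_F(\be_1)$ if, in addition, $\tF\ne F$ and $F$ is \emph{useful}. This means that either $r=0$ and $F(\{0\})<\pc$, or
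\begin{equation}\label{eq:useful}
r>0\quad\text{and}\quad F(\{r\})<\pco,
\end{equation}
where $\pco=\pco(d)$ is the threshold of oriented bond percolation on $\bbZ^d$. The condition $F(\{0\})<\pc$ is clearly necessary. On the other hand, Marchand \cite{Marchand} showed that the restriction in \eqref{eq:useful} is superfluous when $d=2$. The remaining case, in which $d\ge3$, $r>0$ and $F(\{r\})\ge\pco$, is posed as an open question in \cite[Chapter 2]{ADH}. Since $\pco(d)\sim1/d$, any law with an atom at a positive minimum falls into this case once $d$ is large. We settle the question.

\begin{theorem}\label{th:axis}
Let $d\ge2$ and $F(\{0\})<\pc$. If $\tF\prec F$ and $\tF\ne F$, then
\[
\mu_{\tF}(\be_1)<\mu_F(\be_1).
\]
\end{theorem}

Theorem \ref{th:main} below treats all directions. Before stating it, we explain where the difficulty lies.

\subsection{Strict inequalities and edge speeds}

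The method of \cite{BK} is local. Under \eqref{eq:useful}, a geodesic typically crosses a large box at a cost well above the minimum possible. One can therefore plant a cheap path in the box, together with any desired feature, and the geodesic will use it. Later developments of the method, such as those of Andjel and Vares \cite{AV}, Jacquet \cite{Jacquet} and Gorski \cite{Gorski}, also rest on a subcriticality hypothesis of this kind.

Without \eqref{eq:useful}, boxes can be crossed at essentially minimal cost. Let
\[
\Delta=\{y\in[0,\infty)^d:|y|=1\},\qquad \cC(F)=\{y\in\Delta:\mu_F(y)=r\}.
\]
We call the compact convex set $\cC(F)$ the \emph{contact set}. It is non-empty when $r>0$ and $F(\{r\})\ge\pco$, and it gives rise to the flat pieces of the limit shape discovered by Durrett and Liggett \cite{DL}. In the plane, it spans the cone of oriented percolation \cite{Marchand}. A geodesic in direction $\be_1$ might then zigzag between reflected copies of this cone, using almost only edges of weight $r$. No local change would offer it a shortcut.

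In two dimensions, this scenario was excluded by Marchand \cite{Marchand}. Auffinger and Damron \cite{AD} went on to show that the limit shape is differentiable at the ends of the flat piece (see also Damron and Hochman \cite{DH}). The proofs in \cite{Marchand,AD} attach bypasses to the rightmost oriented path, an object with no counterpart for $d\ge3$.

Our starting point is a strict inequality of a different kind. Archer, Hartarsky, Kolesnik, Olesker-Taylor, Schapira and Valesin \cite{Catalan} proved that the threshold of Catalan percolation lies strictly below that of planar oriented site percolation. They switch on extra edges in entire rows at once. Since the rows lie across the time axis, independence in time and translation invariance in space are both retained. An argument of Durrett \cite{Durrett80,Durrett84} then shows that the edge speed strictly increases. Related planar results are due to Andjel and Rolla \cite{AR}, Terra \cite{Terra}, and Leproult and Vares \cite{LV}.

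We observe that the gain from an enhanced row does not depend on planarity. Such a row can translate the whole future of the process, and a translation leaves the law of the future unchanged. Thus a path which takes a shortcut never has to rejoin the path it left.

\subsection{Main results}

For $s\in[0,1)$, let $F_{+s}=(1-s)F+s\delta_r$ be the law obtained by lowering each weight to $r$ with probability $s$.

\begin{theorem}\label{th:main}
Let $d\ge2$ and $r=r(F)$.
\begin{enumerate}
\item[(i)] If $y\ne0$ and $\mu_F(y)=r|y|$, then
\begin{equation}\label{eq:tangent}
\mu_F(y+z)=r|y+z|+o(|z|)\qquad\text{as }z\to0.
\end{equation}
\item[(ii)] If $r>0$ and $\cC(F)\neq\varnothing$, then, for every $s\in(0,1)$,
\begin{equation}\label{eq:growth}
\cC(F_{+s})\supseteq(1-s)\,\cC(F)+s\Delta.
\end{equation}
\item[(iii)] If $\tF\prec F$ and $\tF\ne F$, then, for every $x\in\bbR^d$,
\begin{equation}\label{eq:strict}
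\mu_{\tF}(x)<\mu_F(x)\quad\Longleftrightarrow\quad\mu_F(x)>r(\tF)\,|x|.
\end{equation}
\end{enumerate}
\end{theorem}

By \eqref{eq:strict}, the only obstruction to a strict inequality is the trivial bound $\mu_{\tF}(x)\ge r(\tF)|x|$. The tangency \eqref{eq:tangent} extends the theorem of \cite{AD} to all dimensions, including the critical case $F(\{r\})=\pco$. The inclusion \eqref{eq:growth} is a higher-dimensional analogue of Durrett's linear lower bound on the increase of the edge speed \cite{Durrett84}.

\begin{corollary}\label{cor:polytope}
If $r>0$ and $\pco(d)\le F(\{r\})<1$, then the limit shape is not a polytope.
\end{corollary}

When $F(\{r\})\ge\pco(2)$, the corollary also follows from \cite{AD}, by restricting to a coordinate plane. That argument says nothing for $\pco(d)\le F(\{r\})<\pco(2)$.

We prove \eqref{eq:tangent} in Section \ref{sec:tangent}, which contains the main new argument. The short proof of \eqref{eq:growth} is in Section \ref{sec:growth}, and is not needed later. Section \ref{sec:strict} deduces \eqref{eq:strict} from the tangency. The surgery used there is a variant of that in \cite{BK}, and we give it in full. Estimates of a standard nature are proved in Appendix \ref{app}.

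The only substantial input to Theorem \ref{th:main} is the shape theorem \cite{CD,Kesten}: if $F$ has finite mean and $\mu_F$ is a norm, then, almost surely,
\begin{equation}\label{eq:shape}
\max_{z\in\bbZ^d,\ |z|\le n}\big|T(0,z)-\mu_F(z)\big|=o(n).
\end{equation}
In particular, geodesics then exist between all pairs of vertices.

\subsection{The critical contact set}

We end the introduction with a question. By \eqref{eq:growth}, the contact set opens at least linearly as $F(\{r\})$ increases from $\pco$. In the plane it is a single point when $F(\{r\})=\pco$ \cite{Marchand}. We expect the same for $d\ge3$, but do not prove it. None of our arguments requires a description of $\cC(F)$ in terms of oriented percolation clusters.

\section{Outline of the proof that $\mu_{\tF}<\mu_F$}

\textbf{Step 1} (Edge speed). For a linear form $\ell$, we give an oriented path the score $\ell(\text{displacement})-\text{cost}$. The growth rate $\alpha$ of the best score replaces the speed of the rightmost path. If $\ell$ supports $\mu$ at a contact point, then $\alpha=0$. Moreover, $\alpha$ remains $0$ when all the excess weights $t_e-r$ are doubled.

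\textbf{Step 2} (Enhanced rows). Suppose that such an $\ell$ has $\ell(\be_1)>r$. We enhance $L$ consecutive rows, by letting paths cross them in direction $\be_1$ at cost $r$ per step. By translation invariance, this raises the expected best score by about $L(\ell(\be_1)-r)$.

\textbf{Step 3} (Strict monotonicity). The best path uses only one segment of the enhanced rows, and a single segment can be planted with positive probability. We plant it behind heavy edges. It follows that optimal paths have a positive density of heavy edges, so that $\alpha$ does depend on the excess weights. This contradicts Step 1, and proves the tangency.

\textbf{Step 4} (Slack boxes). If $\mu(x)>r|x|$, then the tangency shows that a supporting hyperplane in direction $x$ avoids all contact points. Geodesics in direction $x$ therefore cannot zigzag between the cones. They cross linearly many boxes at a cost well above the minimum.

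\textbf{Step 5} (Thresholds). Each edge has a threshold weight, above which geodesics abandon it. In a box from Step 4, we can place the threshold of some edge near a value at which $F$ and $\tF$ can be told apart. Interpolating between the two laws gives the strict inequality.

\section{Tangency, $\mu(y+z)=r|y+z|+o(|z|)$}\label{sec:tangent}

For a linear form $\ell$ on $\bbR^d$, write $\ell_i=\ell(\be_i)$ and $\|\ell\|=\max_i|\ell_i|$. We say that $\ell$ \emph{supports} $\mu_F$ at $y$ if $\ell\le\mu_F$ everywhere and $\ell(y)=\mu_F(y)$. These forms are the subgradients of $\mu_F$ at $y$.

\begin{proposition}\label{prop:support}
If $y\ne0$ and $\mu_F(y)=r|y|$, then every $\ell$ supporting $\mu_F$ at $y$ has $\|\ell\|\le r$.
\end{proposition}

We first draw the consequences, and then turn to the proof.

\begin{proof}[Proof of \eqref{eq:tangent}]
As $\mu_F$ is a finite convex function,
\begin{equation}\label{eq:expansion}
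\mu_F(y+z)=\max\{\ell(y+z):\ell\text{ supports }\mu_F\text{ at }y\}+o(|z|).
\end{equation}
The maximum is at most $r|y+z|$ by Proposition \ref{prop:support}, while $\mu_F(y+z)\ge r|y+z|$ always.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:polytope}]
If $F(\{r\})>\pco$, then with positive probability an infinite oriented path of edges of weight $r$ starts at $0$. By \eqref{eq:shape} and compactness, $\cC(F)\ne\varnothing$. By symmetry and convexity, $(1/d,\dots,1/d)\in\cC(F)$. This extends to $F(\{r\})=\pco$, by letting $s\to0$ in $F_{+s}$, because the time constant in each direction is continuous under weak convergence of the law \cite{CK,Kesten,GMPT}.

If the limit shape were a polytope, the error term in \eqref{eq:expansion} would vanish for small $z$. The set $\{y:|y|=1,\ \mu_F(y)=r\}$ would then be non-empty, open and closed in the unit sphere, so it would contain $\be_1$. But $\mu_F(\be_1)>r$, by Lemma \ref{lem:axis} in the appendix.
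\end{proof}

\subsection{Edge speeds}

For $K>0$, let $F^{(K)}$ be the law of $r+K(t_e-r)$. The next lemma, proved in Appendix \ref{app:speed}, lets us work with bounded weights.

\begin{lemma}[Reduction to bounded weights]\label{lem:bounded}
Let $r>0$ and $F\ne\delta_r$. Then $\cC(F^{(K)})=\cC(F)$ for all $K>0$. Moreover, there is a law $H\neq\delta_r$ with bounded support and $r(H)=r$, such that $\mu_F\le\mu_H$ and $\cC(H_{+s})=\cC(F_{+s})$ for all $s\in[0,1)$.
\end{lemma}

The \emph{level} of a vertex is the sum of its coordinates, and \emph{row} $k$ is the set of edges between levels $k-1$ and $k$. A path is \emph{oriented} if each of its steps increases the level. Given a linear form $\ell$, the \emph{score} of a path $\pi$ from $u$ to $v$ is
\[
S(\pi)=\ell(v-u)-T(\pi).
\]
Suppose that $F$ has bounded support. Let $W_n$ be the largest score of an oriented path of $n$ steps from $0$, and let $w_n=\bbE[W_n]$. Continuing an optimal path through fresh rows shows that $w_{n+m}\ge w_n+w_m$. We can therefore define the \emph{edge speed}
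\[
\alpha(F,\ell)=\lim_{n\to\infty}\frac{w_n}n=\sup_{n\ge1}\frac{w_n}n.
\]
It is related to the time constant as follows (see Appendix \ref{app:speed}).

\begin{lemma}[Bounds on the edge speed]\label{lem:speed}
Let $F$ have bounded support and $r>0$. Then, for every $y\in\cC(F)$,
\[
\ell(y)-r\le\alpha(F,\ell)\le\max_{z\in\Delta}\big(\ell(z)-\mu_F(z)\big).
\]
\end{lemma}

Trivially $\alpha(F,\ell)\le\max_i\ell_i-r$. The key fact is that, below this bound, the edge speed is strictly monotone in the excess weights.

\begin{proposition}[Strict monotonicity of the edge speed]\label{prop:speed}
Let $F\ne\delta_r$ have bounded support. If $\alpha(F,\ell)<\max_i\ell_i-r$, then $\alpha(F^{(1/2)},\ell)>\alpha(F,\ell)$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:support}]
If $r=0$, then $\mu_F$ is not a norm, so $\mu_F\equiv0$ and $\ell=0$. If $F=\delta_r$, then $\mu_F=r|\cdot|$. So assume that $r>0$ and $F\ne\delta_r$.

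By scaling and reflecting, we may take $y\in\Delta$. We may also replace each $\ell_i$ by $|\ell_i|$. Indeed, this preserves $\ell\le\mu_F$ by symmetry, and does not decrease $\ell(y)$. Let $H$ be given by Lemma \ref{lem:bounded}. Then $y\in\cC(H)=\cC(H^{(2)})$ and $\ell\le\mu_H$, so Lemma \ref{lem:speed} gives
\[
0=\ell(y)-r\le\alpha(H^{(2)},\ell)\le\alpha(H,\ell)\le0.
\]
Both speeds are therefore $0$. If $\max_i\ell_i>r$, this contradicts Proposition \ref{prop:speed}, applied to $H^{(2)}$.
\end{proof}

\subsection{Enhanced rows}

Fix a direction $i$ and a set of rows $I\subseteq\{1,\dots,n\}$. Consider the oriented paths of $n$ steps from $0$ which step in direction $\be_i$ in every row of $I$. Charge each of these steps $r$, instead of its weight, and let $W_n^I$ be the largest resulting score. This variable does not depend on the weights in the rows of $I$.

\begin{lemma}[Gain from enhanced rows]\label{lem:rows}
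$W_n^I$ has the same law as $W_{n-|I|}+|I|(\ell_i-r)$.
\end{lemma}

\begin{proof}
Deleting the prescribed steps gives a bijection onto the oriented paths of $n-|I|$ steps from $0$. Under this bijection, an edge in row $k\notin I$ is translated by $-|I\cap[1,k]|\,\be_i$. This map on edges is injective and does not depend on the path, so the transported weights are independent with law $F$. Each deleted step contributes $\ell_i-r$ to the score.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:speed}]
Write $\alpha=\alpha(F,\ell)$, and let $r+D$ be the maximum of the support of $F$, so that $D>0$. Call an edge \emph{heavy} if its weight is at least $r+D/2$. Choose $i$ with $\ell_i-r>\alpha$, and an integer $L\ge2$ with
\[
L(\ell_i-r-\alpha)\ge D+4.
\]
Since $w_n/n\to\alpha$, there are infinitely many $n$ with $w_n-w_{n-L}\le L\alpha+1$. Fix such an $n$, and a set $I\subseteq\{1,\dots,n\}$ of $L$ consecutive rows. By Lemma \ref{lem:rows},
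\[
\bbE[W_n^I-W_n]=L(\ell_i-r)-(w_n-w_{n-L})\ge D+3.
\]
On the other hand, $W_n^I-W_n\le LD$, since restoring the true weights costs a path at most $LD$. Hence
\begin{equation}\label{eq:gain}
\bbP\big(W_n^I\ge W_n+D+2\big)\ge\frac1{LD}.
\end{equation}

We now imitate the enhancement by a local change. Let $\pi$ be the path attaining $W_n^I$, with ties broken lexicographically. Let $\sigma$ be its straight segment in the rows of $I$, let $V$ be the set of the $L-1$ interior vertices of $\sigma$, and let $E$ be the set of edges with an endpoint in $V$. The set $E$ lies in the rows of $I$, and is determined by the weights outside these rows. Therefore, replacing the weights on $E$ by fresh independent ones gives a configuration $t'$ with the same law as $t$.

Let $\mathcal A$ be the event that, in $t'$,
\begin{itemize}
\item every edge of $\sigma$, except the first, has weight at most $r+1/L$, and
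\item all other edges of $E$, including the first edge of $\sigma$, are heavy.
\end{itemize}
Given $t$, this event has probability at least $q^{2dL}$, where
\[
q=\min\big\{F([r,r+1/L]),\,F([r+D/2,r+D])\big\}>0.
\]

Suppose that $\mathcal A$ and the event in \eqref{eq:gain} both occur. In $t'$, the score of $\pi$ is at least $W_n^I-D-1>W_n$. A path which avoids $V$ has the same score in $t'$ as in $t$, and this is at most $W_n$. So every optimal path in $t'$ meets $V$. The edge along which it first enters $V$ is heavy, because all edges of $\sigma$ after the first start in $V$.

Since $t'$ has the law of $t$, we have shown the following. With probability at least $c=q^{2dL}/(LD)$, every path attaining $W_n$ has a heavy edge in the rows of $I$. Sum this over $\lfloor n/L\rfloor$ disjoint sets $I$. The lexicographically first optimal path then has at least $c\lfloor n/L\rfloor$ heavy edges on average. Halving all excess weights raises its score by at least $D/4$ per heavy edge. Letting $n\to\infty$ along our sequence, we obtain
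\[
\alpha(F^{(1/2)},\ell)\ge\alpha+\frac{cD}{4L}.\qedhere
\]
\end{proof}

\section{Growth of the contact set, $\cC(F_{+s})\supseteq(1-s)\cC(F)+s\Delta$}\label{sec:growth}

Here we enhance each row with probability $s$, as in \cite{Catalan}, and compare this with enhancing each edge independently. The comparison is made one row at a time, in the manner of McDiarmid \cite{McD81}.

\begin{proof}[Proof of \eqref{eq:growth}]
The case $F=\delta_r$ is trivial. Otherwise, by Lemma \ref{lem:bounded}, we may assume that $F$ has bounded support. We claim that, for all $i$ and $\ell$,
\begin{equation}\label{eq:sprinkle}
\alpha(F_{+s},\ell)\ge(1-s)\,\alpha(F,\ell)+s(\ell_i-r).
\end{equation}

Fix all the weights, and consider one row. Let $W$ be the best score, and $W'\ge W$ the best score after the whole row is lowered to $r$. A path attaining $W'$ uses exactly one edge of this row. So, if the edges of the row are lowered independently with probability $s$, the mean best score is at least $sW'+(1-s)W$. This is the mean obtained by lowering the whole row with probability $s$.

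Applying this to each row in turn, we see that the expected best score under $F_{+s}$ is at least $\bbE[W_n^I]$, where $I$ contains each row independently with probability $s$. Lemma \ref{lem:rows} and the law of large numbers now give \eqref{eq:sprinkle}.

Let $y\in\cC(F)$ and $G=F_{+s}$, and note that $y\in\cC(G)$. Applying \eqref{eq:sprinkle} to $F^{(K)}$, and using Lemmas \ref{lem:bounded} and \ref{lem:speed}, we get
\[
\alpha(G^{(K)},\ell)\ge\ell\big((1-s)y+s\be_i\big)-r.
\]
On oriented paths, the score for $(G^{(K)},\ell)$ is $K$ times the score for $(G,\ell')$, where $\ell'_j=r+(\ell_j-r)/K$. So Lemma \ref{lem:speed} also gives
\[
\alpha(G^{(K)},\ell)\le\max_{z\in\Delta}\big(\ell(z)-r-K(\mu_G(z)-r)\big).
\]
By compactness, the right-hand side tends to $\max_{\cC(G)}\ell-r$ as $K\to\infty$. Hence no linear form separates $(1-s)y+s\be_i$ from the compact convex set $\cC(G)$, so this point belongs to $\cC(G)$. Taking convex combinations over $i$ finishes the proof.
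\end{proof}

\section{Strict inequality, $\mu_{\tF}<\mu_F$}\label{sec:strict}

\subsection{Thresholds}

Fix $x\in\bbR^d$ and let $x_n=\lfloor nx\rfloor$. For an edge $e$ and $\tau\in[0,\infty]$, let $T^{e,\tau}$ be the value of $T(0,x_n)$ when $t_e$ is replaced by $\tau$. The \emph{threshold} of $e$ is
\[
\theta_e=T^{e,\infty}-T^{e,0}\in[0,\infty).
\]
It does not depend on $t_e$. Since a self-avoiding path uses $e$ at most once, we have the standard identity
\begin{equation}\label{eq:threshold}
T^{e,\tau}=T^{e,0}+\min(\tau,\theta_e).
\end{equation}

\begin{proposition}[Thresholds have positive density]\label{prop:threshold}
Let the weights have law $G$, and suppose that $\mu_G(x)>r(G)|x|$. Let $\theta>r(G)$ belong to the support of $G$, and let $\eta>0$. Then
\[
\liminf_{n\to\infty}\frac1n\sum_e\bbP\big(|\theta_e-\theta|\le\eta\big)>0.
\]
\end{proposition}

The proof occupies the next two subsections. We first show how the proposition yields our main results.

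\begin{proof}[Proof of \eqref{eq:strict}]
Write $\tilde r=r(\tF)$. The forward implication holds because $\mu_{\tF}(x)\ge\tilde r|x|$. For the converse, consider
\[
\psi(\theta)=\int\min(t,\theta)\,dF(t)-\int\min(t,\theta)\,d\tF(t).
\]
This function is continuous. It is non-negative since $\tF\prec F$, and not identically zero since $\tF\ne F$. From $\psi(\tilde r)\ge0$ we get $\tilde r\le r(F)$, and so $\psi=0$ on $[0,\tilde r]$.

Let $\Sigma$ be the union of the supports of $F$ and $\tF$. The function $\psi$ is affine on each gap of $\Sigma$, and constant to the right of $\Sigma$. Hence there is $\theta\in\Sigma$ with $\psi(\theta)>0$, and necessarily $\theta>\tilde r$. Choose $\eta>0$ so that $\psi\ge\psi(\theta)/2$ on $[\theta-\eta,\theta+\eta]$.

Let $G_s=(1-s)F+s\tF$, and write $\bbE_s$ for the corresponding expectation. For $0\le s_0<s_1\le1$, we claim that
\begin{equation}\label{eq:russo}
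\bbE_{s_0}[T(0,x_n)]-\bbE_{s_1}[T(0,x_n)]\ge\int_{s_0}^{s_1}\sum_e\bbE_s[\psi(\theta_e)]\,ds.
\end{equation}
If paths are restricted to a large finite box, this holds with equality, by differentiating in $s$ and using \eqref{eq:threshold}. As the box grows, the restricted passage times decrease to the unrestricted ones, and each threshold converges. Fatou's lemma then gives \eqref{eq:russo}. In particular, $\mu_{G_s}(x)$ is non-increasing in $s$.

Now suppose that $\mu_{\tF}(x)=\mu_F(x)>\tilde r|x|$. For each $s\in(0,1)$, the law $G_s$ has support $\Sigma$, and $\mu_{G_s}(x)=\mu_F(x)>r(G_s)|x|$. So Proposition \ref{prop:threshold} applies to it. By \eqref{eq:russo} and Fatou's lemma,
\[
\mu_F(x)-\mu_{\tF}(x)\ge\int_0^1\liminf_{n\to\infty}\frac1n\sum_e\bbE_s[\psi(\theta_e)]\,ds>0,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:axis}]
By \eqref{eq:strict}, it suffices to check that $\mu_F(\be_1)>r(\tF)$. We saw above that $r(\tF)\le r$. If $r=0$, then $\mu_F(\be_1)>0$, because $F(\{0\})<\pc$. If $r>0$ and $F\neq\delta_r$, then $\mu_F(\be_1)>r$, by Lemma \ref{lem:axis}. Finally, if $F=\delta_r$, then $\tF\ne\delta_r$ has mean at most $r$, so $r(\tF)<r=\mu_F(\be_1)$.
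\end{proof}

\subsection{Slack boxes}

From now on, $G$, $x$, $\theta$ and $\eta$ are as in Proposition \ref{prop:threshold}, and we write $\mu=\mu_G$ and $r=r(G)$. Since $\mu(x)>0$, the function $\mu$ is a norm. Let $M=\mu(\be_1)$, so that $r|z|\le\mu(z)\le M|z|$ for all $z$.

Let $\ell$ support $\mu$ at $x$. Then $\ell(x)>r|x|$, so $\|\ell\|>r$. By Proposition \ref{prop:support}, the non-negative functions $\mu-\ell$ and $\mu-r|\cdot|$ have no common zero other than the origin. By compactness, there is $\delta\in(0,M]$ such that
\begin{equation}\label{eq:dichotomy}
\max\big\{\mu(z)-\ell(z),\ \mu(z)-r|z|\big\}\ge2\delta|z|\qquad\text{for all }z\in\bbR^d.
\end{equation}
This is our substitute for usefulness. We set
\[
\kappa=\frac{\delta^2}{1024M}.
\]

For vertices $u$ and $v$, define
\[
\Gamma(u,v)=T(0,x_n)-\big(T(0,u)+r|u-v|+T(v,x_n)\big).
\]
This is the amount that a shortcut of minimal cost from $u$ to $v$ would save.

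For a large integer $L$, partition $\bbZ^d$ into the \emph{boxes} $Lj+[0,L)^d$, for $j\in\bbZ^d$. For a box $Q$, let $Q^+$ be the set of vertices within distance $3L$ of $Q$. We say that $Q$ is
\begin{itemize}
\item \emph{regular}, if $|T(u,v)-\mu(v-u)|\le\kappa L$ for all $u,v\in Q^+$;
\item \emph{slack}, if $\Gamma(y,z)\ge\delta L$ for some vertices $y\in Q$ and $z$ with $|z-y|=L$.
\end{itemize}
A \emph{skeleton} of length $N$ is a sequence of vertices $0=z_0,z_1,\dots,z_N$ with $|z_{k+1}-z_k|=L$ for $k<N$, and $|z_j-z_k|\ge L$ for $j\ne k$. A box contains at most $C(d)$ points of any skeleton. The following Peierls estimate is proved in Appendix \ref{app:peierls}.

\begin{lemma}[Most boxes are regular]\label{lem:peierls}
Let $\rho>0$, and let $L$ be large enough. Almost surely, for all large $N$, every skeleton of length $N$ has at most $\rho N$ points in irregular boxes.
\end{lemma}

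\begin{lemma}[Many boxes are slack]\label{lem:slack}
For every large enough $L$,
\[
\liminf_{n\to\infty}\frac1n\sum_Q\bbP(Q\text{ is regular and slack})>0.
\]
\end{lemma}

\begin{proof}
Let $\gamma$ be a self-avoiding geodesic from $0$ to $x_n$, and put $z_0=0$. As long as $|x_n-z_k|>L$, let $z_{k+1}$ be the last vertex of $\gamma$ within distance $L$ of $z_k$. This produces a skeleton, of length $N\ge|x_n|/L-1$. For $k<N$, let
\[
y_k=z_{k+1}-z_k,\qquad X_k=T(z_k,z_{k+1})-\ell(y_k).
\]
Then $X_k\ge-ML$. Since $\ell(x)=\mu(x)$, we have, almost surely,
\begin{equation}\label{eq:calibrated}
\sum_{k<N}X_k\le T(0,x_n)-\ell(x_n)+ML=o(n).
\end{equation}

Suppose that the box of $z_k$ is regular but not slack. As $\gamma$ is a geodesic,
\[
T(z_k,z_{k+1})-rL=\Gamma(z_k,z_{k+1})<\delta L.
\]
By regularity, and since $\kappa\le\delta$, we get $\mu(y_k)-rL<2\delta L$. Then \eqref{eq:dichotomy} gives $\mu(y_k)-\ell(y_k)\ge2\delta L$. Using regularity once more, $X_k\ge\delta L$.

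By \eqref{eq:calibrated}, the remaining indices $k$ make up a fraction at least $\delta/(\delta+M)-o(1)$ of all indices. Apply Lemma \ref{lem:peierls} with $\rho=\delta/(2\delta+2M)$. It follows that at least $(\rho-o(1))N$ of the points $z_k$ lie in boxes which are both regular and slack. Each box is counted at most $C(d)$ times, and Fatou's lemma completes the proof.
\end{proof}

\subsection{Planting a threshold}

Each edge lies in $Q^+$ for a bounded number of boxes $Q$. Proposition \ref{prop:threshold} is therefore a consequence of Lemma \ref{lem:slack} and the next lemma.

\begin{lemma}[Surgery]\label{lem:surgery}
For every large enough $L$, there is $c>0$ such that, for all $n$ and all boxes $Q$,
\[
\bbP\big(|\theta_e-\theta|\le\eta\text{ for some edge }e\text{ in }Q^+\big)\ge c\,\bbP(Q\text{ is regular and slack}).
\]
\end{lemma}

\begin{proof}
Suppose that $Q$ is regular and slack, with $y$ and $z$ as in the definition. Write $T=T(0,x_n)$. The triangle inequality gives
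\begin{equation}\label{eq:Gamma}
\Gamma(u,v)\le T(u,v),\qquad |\Gamma(u,v)-\Gamma(u,v')|\le T(v,v')+r|v-v'|.
\end{equation}

\emph{A path with frequent turns.} Call a path \emph{monotone} if each coordinate is monotone along it. Let $k=\lceil8M/\delta\rceil$, and take a monotone path from $y$ to $z$. After every $k$th step, insert an extra step along a different axis, choosing signs so that the path remains monotone. This gives a path $\pi$ of at most $2L$ steps, from $y$ to a vertex $z'$ with $|z'-z|\le L/k$. Every vertex of $\pi$ is within $k$ steps of a turn, and $\pi$ and its neighbours lie in $Q^+$. By \eqref{eq:Gamma} and regularity,
\[
\Gamma(y,z')\ge\delta L-\frac{2ML}k-\kappa L\ge\frac{\delta L}2.
\]

\emph{The best shortcut.} Among ordered pairs of vertices of $\pi$, let $(a,b)$ maximise $\Gamma(a,b)-\frac\delta8|a-b|$. Comparing with $(y,z')$, and using \eqref{eq:Gamma} and regularity, we find that
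\begin{equation}\label{eq:long}
\frac{\delta L}4\le\Gamma(a,b)\le M|a-b|+\kappa L.
\end{equation}
Hence $h=|a-b|$ is at least $\delta L/(8M)$. Let $P$ be the part of $\pi$ between $a$ and $b$, and let $V$ be its vertex set. By maximality,
\begin{equation}\label{eq:maximal}
\Gamma(u,v)\le\Gamma(a,b)-\frac\delta8\big(h-|u-v|\big)\qquad\text{for all }u,v\in V.
\end{equation}

A geodesic from $0$ to $a$ meets $V$ only at $a$. Indeed, if it visited $u\in V\setminus\{a\}$, we would have $T(0,u)\le T(0,a)$ and $|u-b|<h$. Then $\Gamma(u,b)\ge\Gamma(a,b)$, contrary to \eqref{eq:maximal}. Likewise, a geodesic from $b$ to $x_n$ meets $V$ only at $b$.

Let $m$ be a turn of $\pi$ within $k+1$ steps of the midpoint of $P$, and assume that $L$ is so large that $k+1\le h/4$. Removing $m$ splits $V$ into two parts, $V^-\ni a$ and $V^+\ni b$. Let $m^\pm\in V^\pm$ be the neighbours of $m$ on $P$. We say that a pair $u,v\in V$ \emph{straddles} $m$ if one of its vertices lies in $V^-$ and the other in $V^+$. Any other pair has $|u-v|\le3h/4$. So, by \eqref{eq:maximal} and the choice of $\kappa$,
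\begin{equation}\label{eq:margin}
\Gamma(u,v)\le\Gamma(a,b)-4\kappa L\qquad\text{if }u,v\in V\text{ do not straddle }m.
\end{equation}

\emph{The new weights.} Fix $\varepsilon>0$ with $4L\varepsilon<\min(\eta,\theta-r,1)$. Let $t'$ be any configuration which agrees with $t$ on the edges with no endpoint in $V$, and in which
\begin{itemize}
\item the edges of $P$, except $\{m,m^+\}$, have weights in $[r,r+\varepsilon]$;
\item all other edges with an endpoint in $V$ have weights in $[\theta-\varepsilon,\theta+\varepsilon]$.
\end{itemize}
We call the edges of the second kind \emph{walls}. Let $e=\{m^-,m\}$. We will show that its threshold $\theta'_e$ in $t'$ is within $\eta$ of $\theta$. For $\tau\in\{r,\infty\}$, let $T'_\tau$ denote passage times in $t'$ when the weight of $e$ is set to $\tau$.

First, we claim that, for every pair $u,v$ straddling $m$,
\begin{equation}\label{eq:inner}
\Big|T'_\tau(u,v)-\big(r(|u-v|-2)+\theta+\min(\tau,\theta)\big)\Big|\le2L\varepsilon.
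\end{equation}
For the upper bound, follow $P$. Between $m^-$ and $m^+$, pass either through $m$, using $e$ and a wall, or through the opposite corner $m^-+m^+-m$, using two walls. For the lower bound, note that a path from $u$ to $v$ has at least $|u-v|$ edges, each of weight at least $r$. One of them has exactly one endpoint in $V^-$, and so is either $e$ or a wall. One of them has exactly one endpoint in $V^+$, and so is a wall. These two edges are distinct, since $V^-$ and $V^+$ are at distance $2$. This proves \eqref{eq:inner}.

Next, we decompose paths at their first and last visits to $V$. For $u\in V$, let $A(u)$ be the infimum of the $t'$-costs of paths from $0$ to $u$ which meet $V$ only at their last vertex. Define $B(v)$ in the same way, for paths from $v$ to $x_n$ which meet $V$ only at their first vertex. Neither quantity involves $e$. The best cost of a path from $0$ to $x_n$ that meets $V$ is
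\begin{equation}\label{eq:decomposition}
\min_{u,v\in V}\big(A(u)+T'_\tau(u,v)+B(v)\big).
\end{equation}
On a path counted by $A(u)$, only the last edge has been modified. By regularity, neighbouring vertices of $Q^+$ are at $t$-passage time at most $M+\kappa L$. Therefore,
\[
A(u)\ge T(0,u)-M-\kappa L,\qquad B(v)\ge T(v,x_n)-M-\kappa L.
\]
Using the geodesics from $0$ to $a$ and from $b$ to $x_n$, we also have
\[
A(a)\le T(0,a)+\theta+\varepsilon,\qquad B(b)\le T(b,x_n)+\theta+\varepsilon.
\]

We can now compare the options. By \eqref{eq:inner}, the pair $(a,b)$ gives a value of at most
\[
T-\Gamma(a,b)+4\theta+1
\]
in \eqref{eq:decomposition}. By \eqref{eq:margin}, a pair which does not straddle $m$ gives at least
\[
T-\Gamma(u,v)-2M-2\kappa L\ge T-\Gamma(a,b)+2\kappa L-2M.
\]
A path avoiding $V$ costs at least $T$, and $T\ge T-\Gamma(a,b)+\delta L/4$ by \eqref{eq:long}.

So, for $L$ large, $T'_\tau(0,x_n)$ equals the minimum in \eqref{eq:decomposition} taken over straddling pairs only. By \eqref{eq:inner},
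\[
\big|T'_\infty(0,x_n)-T'_r(0,x_n)-(\theta-r)\big|\le4L\varepsilon.
\]
By \eqref{eq:threshold}, the difference $T'_\infty(0,x_n)-T'_r(0,x_n)$ equals $(\theta'_e-r)^+$. Our choice of $\varepsilon$ thus gives $|\theta'_e-\theta|\le\eta$.

\emph{The cost of the surgery.} Make all the choices above by a fixed rule. There are at most $C_L$ possible values of $(P,a,m)$, for a constant $C_L$ depending only on $L$ and $d$. One of them is therefore selected with probability at least $\bbP(Q\text{ is regular and slack})/C_L$. For this deterministic value, resample the edges with an endpoint in $V$. The resulting configuration has the original law. Independently of $t$, the fresh weights fall in the prescribed intervals with probability at least $q^{2d(2L+1)}$, where
\[
q=\min\big\{G([r,r+\varepsilon]),\,G([\theta-\varepsilon,\theta+\varepsilon])\big\}>0.
\]
The lemma follows, with $c=q^{2d(2L+1)}/C_L$.
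\end{proof}

\appendix

\section{Classical first-passage percolation theory}\label{app}

\subsection{Contact sets and edge speeds}\label{app:speed}

The first lemma is well known.

\begin{lemma}\label{lem:axis}
If $r>0$ and $F\ne\delta_r$, then $\mu_F(\be_1)>r$.
\end{lemma}

\begin{proof}
Consider a self-avoiding path from $0$ to $n\be_1$ of cost at most $(1+\varepsilon)rn$. It has between $n$ and $(1+\varepsilon)n$ steps, and at most $\varepsilon n$ of them differ from $+\be_1$. For large $n$, there are at most $e^{c(\varepsilon)n}$ paths of this shape, where $c(\varepsilon)\to0$ as $\varepsilon\to0$. By Markov's inequality, each has total excess weight at most $\varepsilon rn$ with probability at most $e^{\varepsilon rn}\,\bbE[e^{r-t_e}]^n$. Since $\bbE[e^{r-t_e}]<1$, the union bound tends to $0$ if $\varepsilon$ is small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:bounded}]
Suppose that $t'_e=f(t_e)$ satisfies $0\le t'_e-r\le K(t_e-r)$ for some $K\ge1$, and let $F'$ be its law. A path $\pi$ from $0$ to $z$ has at least $|z|$ edges, so
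\[
T'(\pi)-r|z|\le K\big(T(\pi)-r|z|\big).
\]
It follows that $\cC(F)\subseteq\cC(F')$. Applied in both directions, this gives $\cC(F^{(K)})=\cC(F)$ for all $K>0$.

Next, choose $\varepsilon>0$ with $\bbP(t_e\ge r+\varepsilon)>0$, and $K\ge1$ with $r+K\varepsilon\ge\bbE[t_e\mid t_e\ge r+\varepsilon]$. Let $H$ be the law of
\[
t'_e=r+K\min(t_e-r,\varepsilon).
\]
Then $\cC(F)\subseteq\cC(H)$, by the above. Also $\bbE[t_e\mid t'_e]\le t'_e$. Taking the conditional mean of the $t$-cost of a $t'$-geodesic gives $\mu_F\le\mu_H$, and hence $\cC(H)\subseteq\cC(F)$. The same $\varepsilon$ and $K$ work for $F_{+s}$, whose image under this map is $H_{+s}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:speed}]
We have $W_n\le\max_{z\in n\Delta\cap\bbZ^d}(\ell(z)-T(0,z))$, so the upper bound follows from \eqref{eq:shape}.

We turn to the lower bound. Adding a constant to all the $\ell_i$ adds that constant to both sides, so we may assume that $\ell(y)=r$. Suppose, for a contradiction, that $\alpha(F,\ell)=-2\varepsilon<0$. Then $w_m\le-2\varepsilon m$ for all $m$. Changing one row changes $W_m$ by at most $D$, the diameter of the support of $F$. So the bounded differences inequality \cite{McD89} gives, for a small enough fixed $\lambda>0$ and all $m$,
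\[
\bbE[e^{\lambda W_m}]\le e^{\lambda w_m+\lambda^2D^2m/8}\le e^{-\lambda\varepsilon m}.
\]

Let $\beta(\pi)$ be the number of steps of $\pi$ that decrease the level. Let $\Pi_N$ be the set of paths from $0$ which end upon first reaching level $Nm$. Cut such a path at its first visits to the levels $m,2m,\dots,Nm$. A piece with $k\ge1$ decreasing steps has $m+2k$ steps in all. It thus has at most $(2m+4k+1)^d$ possible displacements, and score at most $\|\ell\|(m+2k)$. A piece with no decreasing step is oriented. It has at most $(m+1)^d$ possible displacements, and its score is bounded by the translate of $W_m$ to its starting point.

Distinct oriented pieces use disjoint rows, so these translates are independent. Summing over the displacement and the value of $k$ for each piece, we find that, for $A>0$,
\[
\bbE\Big[\sup_{\pi\in\Pi_N}e^{\lambda S(\pi)-A\beta(\pi)}\Big]
\le\Big((m+1)^de^{-\lambda\varepsilon m}+\sum_{k\ge1}(2m+4k+1)^de^{\lambda\|\ell\|(m+2k)-Ak}\Big)^N.
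\]
Choose $m$, and then $A$, so large that the right-hand side is at most $e^{-2N}$. By Markov's inequality and the Borel--Cantelli lemma, almost surely, for all large $N$,
\begin{equation}\label{eq:backward}
\lambda S(\pi)-A\beta(\pi)\le-N\qquad\text{for all }\pi\in\Pi_N.
\end{equation}

Now let $\gamma$ be a geodesic from $0$ to a vertex of level $Nm$ within bounded distance of $Nmy$. Since $y\in\cC(F)$, we have $T(\gamma)=rNm+o(N)$, and so $S(\gamma)=o(N)$. The path $\gamma$ has $Nm+2\beta(\gamma)$ steps, each of cost at least $r>0$, so $\beta(\gamma)=o(N)$. At most $2\beta(\gamma)$ of its steps come after its first visit to level $Nm$. Removing them changes the score by $o(N)$, as the weights are bounded. The remaining path violates \eqref{eq:backward}.
\end{proof}

\subsection{Regular boxes}\label{app:peierls}

\begin{proof}[Proof of Lemma \ref{lem:peierls}]
We first replace regularity by a local event. Let $\mu_0>0$ be such that $\mu\ge\mu_0|\cdot|$, and fix an integer $K$ with $\mu_0K>M(d+6)+2\kappa$. Let $\Lambda$ be the set of vertices within distance $KL$ of $Q^+$, and let $T_\Lambda$ denote passage times along paths in $\Lambda$. Let $\mathcal R_Q$ be the event that
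\begin{align*}
T_\Lambda(u,v)&\ge\mu(v-u)-\kappa L\quad\text{for all }u,v\in\Lambda,\\
T_\Lambda(u,v)&\le\mu(v-u)+\kappa L\quad\text{for all }u,v\in Q^+.
\end{align*}
The diameter of $Q^+$ is at most $(d+6)L$. So, on $\mathcal R_Q$, travelling from $Q^+$ to distance $KL$ from $Q^+$ costs more than $T_\Lambda(u,v)$, for any $u,v\in Q^+$. Hence $T=T_\Lambda$ on $Q^+$, and $Q$ is regular.

For the same reason, $\mathcal R_Q$ occurs whenever $|T(u,v)-\mu(v-u)|\le\kappa L$ for all $u,v\in\Lambda$. The latter event has probability tending to $1$ as $L\to\infty$. To see this, apply \eqref{eq:shape} at each of the boundedly many points of an $\varepsilon L$-net of $\Lambda$, with $\varepsilon$ small, and use the triangle inequality. Thus $p_L=1-\bbP(\mathcal R_Q)\to0$. Moreover, the events $\mathcal R_Q$ have a range of dependence which, measured in boxes, is bounded uniformly in $L$.

The sequence of boxes visited by a skeleton of length $N$ can be chosen in at most $3^{dN}$ ways. Suppose that more than $\rho N$ of its points lie in irregular boxes. Then $\mathcal R_Q$ fails for at least $c\rho N$ of the visited boxes whose sets $\Lambda$ are pairwise disjoint, where $c>0$ depends only on $d$ and $K$. So the probability that some skeleton of length $N$ has this property is at most
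\[
3^{dN}\,2^{N+1}\,p_L^{c\rho N}.
\]
For $L$ large this is summable in $N$, and the Borel--Cantelli lemma applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AR} E.~Andjel and L.~T.~Rolla, On the one-dimensional contact process with enhancements, arXiv:2312.02059.

\bibitem{AV} E.~Andjel and M.~E.~Vares, First passage percolation and escape strategies, \emph{Random Structures Algorithms} 47 (2015).

\bibitem{Catalan} E.~Archer, I.~Hartarsky, B.~Kolesnik, S.~Olesker-Taylor, B.~Schapira and D.~Valesin, Catalan percolation, arXiv:2404.19583.

\bibitem{AD} A.~Auffinger and M.~Damron, Differentiability at the edge of the percolation cone and related results in first-passage percolation, \emph{Probab. Theory Related Fields} 156 (2013).

\bibitem{ADH} A.~Auffinger, M.~Damron and J.~Hanson, \emph{50 Years of First-Passage Percolation}, University Lecture Series 68, American Mathematical Society, 2017.

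\bibitem{BK} J.~van den Berg and H.~Kesten, Inequalities for the time constant in first-passage percolation, \emph{Ann. Appl. Probab.} 3 (1993).

\bibitem{CD} J.~T.~Cox and R.~Durrett, Some limit theorems for percolation processes with necessary and sufficient conditions, \emph{Ann. Probab.} 9 (1981).

\bibitem{CK} J.~T.~Cox and H.~Kesten, On the continuity of the time constant of first-passage percolation, \emph{J. Appl. Probab.} 18 (1981).

\bibitem{DH} M.~Damron and M.~Hochman, Examples of nonpolygonal limit shapes in i.i.d.\ first-passage percolation and infinite coexistence in spatial growth models, \emph{Ann. Appl. Probab.} 23 (2013).

\bibitem{Durrett80} R.~Durrett, On the growth of one dimensional contact processes, \emph{Ann. Probab.} 8 (1980).

\bibitem{Durrett84} R.~Durrett, Oriented percolation in two dimensions, \emph{Ann. Probab.} 12 (1984).

\bibitem{DL} R.~Durrett and T.~M.~Liggett, The shape of the limit set in Richardson's growth model, \emph{Ann. Probab.} 9 (1981).

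\bibitem{GMPT} O.~Garet, R.~Marchand, E.~B.~Procaccia and M.~Th\'eret, Continuity of the time and isoperimetric constants in supercritical percolation, \emph{Electron. J. Probab.} 22 (2017).

\bibitem{Gorski} C.~Gorski, Strict monotonicity for first passage percolation on graphs of polynomial growth and quasi-trees, \emph{Ann. Probab.} 52 (2024).

\bibitem{Jacquet} A.~Jacquet, Geodesics in first-passage percolation cross any pattern, arXiv preprint (2022).

\bibitem{Kesten} H.~Kesten, Aspects of first passage percolation, in \emph{\'Ecole d'\'et\'e de probabilit\'es de Saint-Flour XIV}, Lecture Notes in Mathematics 1180, Springer, 1986.

\bibitem{LV} L.~Leproult and M.~E.~Vares, Critical oriented percolation enhanced along random supercritical horizontal lines, arXiv:2610.18312.

\bibitem{Marchand} R.~Marchand, Strict inequalities for the time constant in first passage percolation, \emph{Ann. Appl. Probab.} 12 (2002).

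\bibitem{McD81} C.~McDiarmid, General percolation and random graphs, \emph{Adv. Appl. Probab.} 13 (1981).

\bibitem{McD89} C.~McDiarmid, On the method of bounded differences, in \emph{Surveys in Combinatorics 1989}, Cambridge University Press, 1989.

\bibitem{Terra} C.~Terra, Monotonicity of the critical point in two-dimensional oriented percolation with enhancement, arXiv:2502.10315.

\end{thebibliography}

\end{document}
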